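# Anti-concentration, absolute continuity and the optimal fourth moment theorem on Wigner chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove free analogues of three basic theorems on Gaussian polynomials. The first is a Carbery–Wright inequality with the optimal exponent and an absolute constant. The second says that every non-constant self-adjoint finite sum of multiple Wigner integrals has an absolutely continuous law, as conjectured by Speicher and Mai. The third gives the exact rate in the free fourth moment theorem, in total variation and in all Wasserstein distances, together with uniform convergence of densities.

## 1. Results and previous work

Let $I_k(f)$ be the multiple Wigner integral of $f\in L^2(\mathbb R_+^k)$, let $\tau$ be the trace, and put $\|F\|_2=\tau(F^*F)^{1/2}$. Let $\mathcal P_d$ be the space of all sums $I_0(f_0)+\dots+I_d(f_d)$. It contains the polynomials of degree at most $d$ in any number of free semicircular variables. The law of a self-adjoint $F$ is denoted by $\mu_F$, and the standard semicircle law by $\sigma$.

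**Theorem A (free Carbery–Wright inequality).** *If $d\ge1$, $F\in\mathcal P_d$ and $\|F\|_2=1$, then*
$$\tau\big(1_{[0,\varepsilon]}(|F|)\big)\le 9\,\varepsilon^{1/d}\qquad(\varepsilon>0).$$
*In particular, if $F\in\mathcal P_d$ is self-adjoint with variance $1$, then $\mu_F(J)\le9|J|^{1/d}$ for every interval $J$.*

The $d$-th power of a semicircular variable shows that the exponent is optimal. The Gaussian inequality is in [CW]. The best previous exponent I know is $1/(2^d-1)$, due to Banna and Mai [BM]. Their result allows more general variables than semicircular ones, but only finitely many, and its constant depends on the polynomial.

**Theorem B (absolute continuity).** *If $F\in\mathcal P_d$ is self-adjoint and non-constant, then $\mu_F$ is absolutely continuous.*

This is the free analogue of Shigekawa's theorem [Sh]. Mai [Ma] proved that $\mu_F$ has no atoms and, following Speicher, conjectured Theorem B. For polynomials in finitely many semicircular variables it follows from work of Shlyakhtenko and Skoufranis [SS]. That argument uses algebraicity of the Cauchy transform, which is not available for general kernels.

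**Theorem C (optimal fourth moment theorem).** *Let $q\ge2$, let $F=I_q(f)$ be self-adjoint with $\tau(F^2)=1$, and put*
$$M=\max\{|\tau(F^3)|,\ \tau(F^4)-2\}.$$
*There are positive constants $c_q,C_q,\varepsilon_q$, depending only on $q$, with the following properties.*

1. *If* dist *is the total variation distance, the Kolmogorov distance, or a Wasserstein distance $W_r$ with $1\le r\le\infty$, then*
$$c_qM\le \operatorname{dist}(\mu_F,\sigma)\le C_qM.$$
2. *If $M\le\varepsilon_q$, then $\mu_F$ has density*
$$p_F(x)=\frac{\psi(x)}{2\pi}\sqrt{(x-a)(b-x)}\,1_{[a,b]}(x),$$
*where $\psi$ is holomorphic on $|z|<5/2$ and $|a+2|+|b-2|+\sup|\psi-1|\le C_qM$. Moreover $\|p_F-p_\sigma\|_\infty\le C_q\sqrt M$.*

Write $\kappa_4=\tau(F^4)-2$. Kemp, Nourdin, Peccati and Speicher [KNPS] proved that $\kappa_4\to0$ implies weak convergence to $\sigma$. The best general rate was Cébron's $W_2\le q^{3/4}\kappa_4^{1/4}$ [Ce]. The order $\kappa_4^{1/2}$ was known for fully symmetric kernels [BC, Ce]; see also the recent paper [CL]. We always have $M\le C_q\kappa_4^{1/2}$, and $M=\kappa_4$ for odd $q$. I know of no earlier result in total variation or for densities on a general Wigner chaos. The Gaussian counterparts are [NP15] and [HMP].

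**Method.** The proof of Theorem C parallels the proof of the free Poisson limit theorem by Nourdin and Peccati [NP13]. They write one scalar quantity as a sum of squared norms of contractions, so that a single numerical condition controls every contraction. They then enumerate the iterated contractions in higher moments. For Theorem C we carry out this scheme quantitatively, for all orders at once.

For Theorems A and B we bound a sum of squares by a *dimension*. The squared norms of the first contractions of an orthonormal basis of a space $V$ add up to at most $\dim V$. Each linear relation satisfied by the semicircular generators on $V$ uses one unit of this sum. What remains gives anti-concentration, and also shows that a vector can satisfy essentially only one polynomial relation.

None of the three problems is treated in [NP13], although its Remark 1.6 records that regularity on a single chaos was unknown.

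## 2. Notation

We use the Fock model of [BS]. Let $(e_i)_{i\ge1}$ be a real orthonormal basis of $H=L^2(\mathbb R_+)$. The full Fock space $\mathcal F=\bigoplus_k H^{\otimes k}$ has the orthonormal basis $(e_w)$ indexed by finite words, with $e_\emptyset=\Omega$. Put $\ell_ie_w=e_{iw}$ and $s_i=\ell_i+\ell_i^*$. Thus $\ell_i^*f=e_i\frown_1f$ is a first contraction. If $\omega$ is the projection onto $\Omega$, then
$$\ell_i^*\ell_j=\delta_{ij},\qquad \sum_{i\le n}\ell_i\ell_i^*\le1-\omega. \tag{1}$$

For $f=\sum_{k\le d} f_k\in\mathcal F_{\le d}$, write $I(f)=\sum_k I_k(f_k)$. This operator lies in the separable algebra $\mathcal A=C^*(1,s_1,s_2,\dots)$. We have $I(f)\Omega=f$, $\tau=\langle\,\cdot\,\Omega,\Omega\rangle$ and $\|I(f)\|_2=\|f\|$. We use two results of [BS]:
$$\|I_k(f)\|\le(k+1)\|f\|,\qquad I_k(f)I_l(g)=\sum_{r=0}^{\min(k,l)}I_{k+l-2r}(f\frown_rg). \tag{2}$$
Here $f\frown_r g$ integrates the last $r$ variables of $f$, in reverse order, against the first $r$ variables of $g$. In particular,
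$$s_iI(g)=I(\ell_ig)+I(\ell_i^*g). \tag{3}$$

The union $\mathcal P=\bigcup_d\mathcal P_d$ is an algebra. The *degree* of $I(f)\neq0$ is the largest $k$ with $f_k\ne0$, and this $f_k$ is its *top kernel*. The top kernel of a product is the tensor product of the top kernels.

## 3. A sum-of-squares inequality

A *tree* is a set $\Sigma$ of words of bounded length that contains the empty word and is closed under deleting the first letter. Put
$$\Sigma^+=\{\emptyset\}\cup\{iw:\ i\ge1,\ w\in\Sigma\},\qquad \partial\Sigma=\Sigma^+\setminus\Sigma .$$
For a set $S$ of words, $\mathcal F_S$ is the closed span of $\{e_w:w\in S\}$.

Let $\xi\neq0$ be a vector in a unital $*$-representation of $B(\mathcal F)$. The representation need not be normal, and we omit it from the notation. Put $t(\xi)=\|\omega\xi\|^2/\|\xi\|^2$. Define two seminorms on $\mathcal F_{\Sigma^+}$:
$$\alpha_\xi(f)=\inf_{g\in\mathcal F_\Sigma}\|I(f+g)\xi\|,\qquad
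\beta_\xi(f)=\inf_{g\in\mathcal F_\Sigma}\Big(\sum_i\|I(\ell_i^*(f+g))\xi\|^2\Big)^{1/2}.$$

**Proposition 1.** *Suppose that $\|I(g)\xi\|\ge c\|g\|$ for all $g\in\mathcal F_\Sigma$, where $c>0$. Then:*

* (a) *$\beta_\xi(y)\ge c\|y\|$ for $y\in\mathcal F_{\partial\Sigma}$;*
* (b) *$\tfrac12t(\xi)\,\beta_\xi\le\alpha_\xi\le2\beta_\xi$;*
* (c) *on $\mathcal F_{\Sigma^+}$, the map $\Phi f=I(f)\xi$ has closed range and a kernel of dimension at most one.*

*Proof.* Write $t,\alpha,\beta$ for $t(\xi),\alpha_\xi,\beta_\xi$. Each $\ell_i^*$ maps $\mathcal F_{\Sigma^+}$ into $\mathcal F_\Sigma$. For $y\in\mathcal F_{\partial\Sigma}$ and $g\in\mathcal F_\Sigma$ we have $\sum_i\|\ell_i^*(y+g)\|^2\ge\|y\|^2$. This gives (a).

We prove (b) together with the following assertion:

$(*)$ Every two-dimensional subspace $Y\subset\mathcal F_{\partial\Sigma}$ contains a unit vector $y$ with $\alpha(y)\ge\beta(y)/4$.

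*Step 1: a finite alphabet.* Allow only the letters $1,\dots,n$, both in $\Sigma$ and in $\Sigma^+$. The space $V=\Phi\mathcal F_\Sigma$ contains $\xi$ and has dimension $|\Sigma|<\infty$. Let $\Pi$ be the projection onto $V$. For $u=(u_i)\in V^n$ put
$$Lu=\sum_i\ell_iu_i,\qquad L'u=\sum_i\ell_i^*u_i,\qquad Bu=\Pi^\perp\sum_is_iu_i=\Pi^\perp(L+L')u.$$
By (1), $L$ is an isometry. Consider the nonnegative quadratic form
$$\mathcal E(u)=\|\Pi Lu\|^2+\|\Pi^\perp L'u\|^2$$
on $V^n$. Since $\|\Pi\ell_i\Pi\|_{HS}=\|\Pi\ell_i^*\Pi\|_{HS}$, inequality (1) gives
$$\operatorname{Tr}\mathcal E=\sum_i\big(\|\Pi\ell_i\Pi\|_{HS}^2+\|\Pi^\perp\ell_i^*\Pi\|_{HS}^2\big)=\sum_i\|\ell_i^*\Pi\|_{HS}^2\le\dim V-t. \tag{4}$$
If $Bu=0$, then $\Pi^\perp L'u=-\Pi^\perp Lu$, and so $\mathcal E(u)=\|u\|^2$.

Define $D:\mathcal F_{\Sigma^+}\to V^n$ by $Df=(\Phi\ell_i^*f)_i$. Its kernel is $\mathbb C\Omega$. By (3),
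$$\sum_is_iI(\ell_i^*f)=I(f)+I\Big(\sum_i(\ell_i^*)^2f-\omega f\Big),$$
and the last argument lies in $\mathcal F_\Sigma$. Hence $BDf=\Pi^\perp\Phi f$.

It follows that $B$ vanishes on $K=D\mathcal F_\Sigma$, which has dimension $\dim V-1$. Subtracting the contribution of $K$ from (4), we get
$$\operatorname{Tr}\big(\mathcal E|_{K^\perp}\big)\le1-t. \tag{5}$$

Let $u\in K^\perp$ be a unit vector, and put $a=\|\Pi^\perp Lu\|\le1$ and $b=\|\Pi^\perp L'u\|$. By (5), $b\le1$, so $\|Bu\|\le2$. Also
$$1-\mathcal E(u)=a^2-b^2\le2a(a-b)\le2\|Bu\|. \tag{6}$$
By (5) and (6), $\|Bu\|\ge t/2$. Moreover, of any two orthonormal vectors in $K^\perp$, one has $\mathcal E(u)\le1/2$ and therefore $\|Bu\|\ge1/4$.

Let $u(f)$ be the projection of $Df$ onto $K^\perp$. Then $\beta(f)=\|u(f)\|$ and $\alpha(f)=\|Bu(f)\|$. By (a), the map $f\mapsto u(f)$ is injective on $\mathcal F_{\partial\Sigma}$. This proves (b) and $(*)$ for a finite alphabet.

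*Step 2: the full alphabet.* Let $\theta_n$ project $\mathcal F$ onto the span of the words in the letters $1,\dots,n$. Let $\Sigma_n$ be the set of such words in $\Sigma$. Let $\alpha_n(f),\beta_n(f)$ be the seminorms of Step 1 for $\Sigma_n$, evaluated at $\theta_nf$.

By (2), these seminorms are bounded by $C\|f\|$ uniformly in $n$. They converge pointwise to $\alpha,\beta$, because $\theta_nf\to f$ and the spaces $\mathcal F_{\Sigma_n}$ increase to a dense subspace of $\mathcal F_\Sigma$. The convergence is therefore uniform on compact sets. Since $\theta_n$ is injective on $Y$ for large $n$, both (b) and $(*)$ pass to the limit.

*Step 3: proof of (c).* The space $V=\Phi\mathcal F_\Sigma$ is closed by hypothesis. Let $\Pi$ be the projection onto it, and let $T=\Pi^\perp\Phi|_{\mathcal F_{\partial\Sigma}}$, so that $\|Ty\|=\alpha(y)$. By (a) and $(*)$, the spectral projection of $|T|$ for $[0,c/4)$ has rank at most one. Hence $T$ has closed range and $\dim\ker T\le1$. Finally, $\Phi\mathcal F_{\Sigma^+}=V\oplus\operatorname{ran}T$, and the kernel of $\Phi$ on $\mathcal F_{\Sigma^+}$ is isomorphic to $\ker T$. ∎

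## 4. Proof of Theorem A

We prove a stronger statement. For every unit vector $\xi\in\mathcal F$ with $t=|\langle\xi,\Omega\rangle|^2>0$,
$$\|P\xi\|\ge(t/9)^d\,\|P\|_2\qquad(P\in\mathcal P_d). \tag{7}$$

The case $d=0$ is trivial. Assume (7) for $d$, put $c=(t/9)^d$, and let $\Sigma$ consist of all words of length at most $d$. Consider the vector $\xi'=\xi\oplus c\Omega$ in $\mathcal F\oplus\mathcal F$. For $g\in\mathcal F_\Sigma$,
$$\|I(g)\xi'\|^2=\|I(g)\xi\|^2+c^2\|g\|^2\le2\|I(g)\xi\|^2 .$$
Thus $\beta_{\xi'}\le\sqrt2\,\beta_\xi$. Proposition 1(b) applies to both vectors. For $f\in\mathcal F_{\le d+1}$ it gives
$$\alpha_{\xi'}(f)\le2\beta_{\xi'}(f)\le2\sqrt2\,\beta_\xi(f)\le\frac{4\sqrt2}{t}\,\|I(f)\xi\|.$$

For any $g\in\mathcal F_\Sigma$, the induction hypothesis gives
$$\begin{aligned}c\|f\|&\le c\|f+g\|+\|I(g)\xi\|\\
&\le c\|f+g\|+\|I(f+g)\xi\|+\|I(f)\xi\|\\
&\le\sqrt2\,\|I(f+g)\xi'\|+\|I(f)\xi\|.\end{aligned}$$
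Taking the infimum over $g$ yields $c\|f\|\le(8/t+1)\|I(f)\xi\|\le(9/t)\|I(f)\xi\|$. This proves (7).

As in [BM], we now test on a spectral projection. Let $p=1_{[0,\varepsilon]}(|F|)$, which we may assume is nonzero, and take $\xi=\tau(p)^{-1/2}p\Omega$. Then $t=\tau(p)$ and $\|F\xi\|\le\varepsilon$, so (7) gives $\tau(p)\le9\varepsilon^{1/d}$. The statement about intervals follows by normalizing $F-x$, since $\|F-x\|_2\ge1$ when $F$ has variance $1$. ∎

## 5. Proof of Theorem B

The plan is to attach to almost every spectral value $x$ a right factor $Q(x)$ of $F-x$, of minimal degree among the relations that hold at $x$. These factors lie on countably many Lipschitz curves. By minimality, applying Proposition 1 to $Q(x)$ loses only one power of $t$.

### 5.1 Annihilators are principal

For a state $\phi$ on $\mathcal A$, put $\|P\|_\phi=\phi(P^*P)^{1/2}$.

**Lemma 2.** *Suppose that the left ideal $N=\{P\in\mathcal P:\|P\|_\phi=0\}$ is nonzero. Then $N=\mathcal PQ$ for some $Q$ of degree $k\ge1$, and there is $c>0$ with $\|P\|_\phi\ge c\|P\|_2$ for all $P\in\mathcal P_{k-1}$.*

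*Proof.* Extend $\phi$ to a state on $B(\mathcal F)$, let $\xi$ be its GNS vector, and put $\Phi f=I(f)\xi$. Let $k\ge1$ be the least integer such that $\Phi$ is not bounded below on $\mathcal F_{\le k}$. By Proposition 1(c), $\Phi$ has closed range on $\mathcal F_{\le k}$, and its kernel there has dimension exactly one. Let $Q\Omega$ span this kernel. Then $Q$ has degree $k$. Rescale $Q$ so that its top kernel $h$ satisfies $\langle h,e_w\rangle=1$ for some word $w$ of length $k$.

We now use a Schreier transversal, as in the algebraic theory of free algebras [Le]. For $j\ge k-1$, let $\Sigma_j$ be the tree of words of length at most $j$ that do not end in $w$. Then $\Sigma_j^+=\Sigma_{j+1}\cup\{w\}$, and hence
$$\mathcal F_{\Sigma_j^+}=\mathcal F_{\Sigma_{j+1}}\dotplus\mathbb C\,Q\Omega .$$
Suppose $\Phi$ is bounded below on $\mathcal F_{\Sigma_j}$. By Proposition 1(c), on $\mathcal F_{\Sigma_j^+}$ it has closed range and kernel $\mathbb C\,Q\Omega$. It is therefore bounded below on $\mathcal F_{\Sigma_{j+1}}$. By induction from $j=k-1$, it is bounded below on every $\mathcal F_{\Sigma_j}$.

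Next, every $P\in\mathcal P_j$ can be written as $P'Q+I(g)$ with $P'\in\mathcal P$ and $g\in\mathcal F_{\Sigma_j}$. This is trivial for $j=k-1$. For $j\ge k$, write the degree-$j$ kernel of $P$ as $u\otimes e_w+v$, with $u\in H^{\otimes(j-k)}$ and $v\in\mathcal F_{\Sigma_j}$. The degree-$j$ kernel of $P-I(u)Q$ is $v-u\otimes(h-e_w)$, which lies in $\mathcal F_{\Sigma_j}$. The lower-order part is handled by induction.

If $P\in N$, this decomposition gives $\Phi g=0$, so $g=0$. ∎

### 5.2 Factors of $F-x$ lie on Lipschitz curves

For finitely many variables, factorizations of $F-x$ are studied in [Vo], and finiteness of factorizations is proved by algebraic geometry in [BHL]. We need a version for $\mathcal P$.

**Lemma 3.** *Let $F$ have degree $d$, and let $1\le k\le d$. There are countably many Lipschitz maps $Q_\nu:J_\nu\to\mathcal P_k$, defined on compact intervals (possibly points), with the following properties.*

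* *Each $Q_\nu(x)$ has degree $k$ and a top kernel of norm one.*
* *If $x\in\mathbb R$ and $F-x=PQ$ with $P,Q\in\mathcal P$ and $\deg Q=k$, then $Q$ is a scalar multiple of $Q_\nu(x)$ for some $\nu$ with $x\in J_\nu$.*

*Proof.* Assume that at least one such factorization exists, and put $l=d-k$. The top kernels $p_l,q_k$ of $P,Q$ satisfy $p_l\otimes q_k=f_d$. This determines them up to reciprocal scalars. Fix a choice with $\|q_k\|=1$. Let $Z$ be the set of triples $(x,P,Q)\in\mathbb C\times\mathcal P_l\times\mathcal P_k$ with these top kernels and with $PQ=F-x$.

*The span of $Z$ is finite-dimensional.* We show by induction on $j$ that the kernels $p_{l-j},q_{k-j}$ of $P,Q$ lie in fixed finite-dimensional spaces. Kernels of negative order are zero. For $j\geq1$, formula (2) shows that the kernel of $PQ$ of order $d-j$ equals
$$p_l\otimes q_{k-j}+p_{l-j}\otimes q_k$$
plus contractions of $p_{l-i}$ with $q_{k-i'}$, where $i,i'<j$. By induction, the displayed expression lies in a fixed finite-dimensional space.

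It remains to check that the linear map $(u,v)\mapsto p_l\otimes u+v\otimes q_k$ has a finite-dimensional kernel. In a nonzero element of this kernel, both $u$ and $v$ are nonzero. Taking the inner product with $v$ in the first $l-j$ variables shows that $q_k=a\otimes u$ for some $a\in H^{\otimes j}$. This determines $u$ up to a scalar, and $u$ determines $v$. So the kernel has dimension at most one.

Thus $Z$ is a complex affine algebraic subset of a finite-dimensional space.

*The fibre of $Z$ over each $x$ is finite.* The vector $\zeta=QQ^*\Omega$ satisfies
$$\langle\zeta,\Omega\rangle=\|Q\|_2^2\le\|\zeta\|\le C_d\|Q\|_2^2,\qquad \|P\zeta\|\le\|PQ\|\,\|Q\|_2 .$$
Applying (7) to $\zeta/\|\zeta\|$ gives $\|P\|_2\|Q\|_2\le C_d'\|F-x\|$. Since $\|P\|_2\ge\|p_l\|>0$ and $\|Q\|_2\ge1$, the fibre is bounded. A bounded complex affine algebraic set is finite.

The part of $Z$ with $x\in\mathbb R$ is therefore a semialgebraic set with finite fibres over $\mathbb R$. By $C^1$ cell decomposition [vdD, Chapter 7], such a set is a finite union of points and graphs of $C^1$ maps on open intervals. Exhaust these intervals by compact ones and take the $Q$-components. ∎

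### 5.3 Conclusion

Let $F=F^*$ have degree $d\ge1$, and put $\mu=\mu_F$. Consider the trace-preserving conditional expectation onto $W^*(F)\cong L^\infty(\mu)$. Since $\mathcal A$ is separable, its restriction to $\mathcal A$ is given by a measurable family of states $\phi_x$, defined for $\mu$-almost every $x$. For Borel sets $E$ and $P\in\mathcal A$,
$$\|P\,1_E(F)\Omega\|^2=\tau\big(P^*P\,1_E(F)\big)=\int_E\|P\|_{\phi_x}^2\,d\mu(x). \tag{8}$$
Almost everywhere $\phi_x(F)=x$ and $\phi_x(F^2)=x^2$, so $\|F-x\|_{\phi_x}=0$.

For $1\le k\le d$, a map $Q_\nu$ from Lemma 3, and an integer $n\ge1$, put
$$E=\big\{x\in J_\nu:\ \|Q_\nu(x)\|_{\phi_x}=0,\ \text{ and }\ \|P\|_{\phi_x}\ge\tfrac1n\|P\|_2\ \text{ for all }P\in\mathcal P_{k-1}\big\}.$$
These sets are measurable, by continuity of $Q_\nu$ and separability of $\mathcal P_{k-1}$. There are countably many of them. They cover $\mu$-almost every $x$, because the generator given by Lemma 2 for $\phi_x$ is a right factor of $F-x$. So it suffices to show that each $\mu|_E$ is absolutely continuous.

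Let $\Lambda$ be a Lipschitz constant of $Q_\nu$ in operator norm. Let $J$ be a bounded interval with $t=\mu(E\cap J)>0$. Choose $y\in E\cap J$ and put
$$\xi=t^{-1/2}\,1_{E\cap J}(F)\,\Omega .$$
This is a unit vector with $t(\xi)=t$. For $x\in E\cap J$ we have $\|Q_\nu(y)\|_{\phi_x}\le\|Q_\nu(y)-Q_\nu(x)\|\le\Lambda|J|$. By (8),
$$\|Q_\nu(y)\xi\|\le\Lambda|J|.$$

Formula (8) also gives $\|P\xi\|\ge\|P\|_2/n$ on $\mathcal P_{k-1}$. Apply Proposition 1(a) and (b) to the tree of all words of length less than $k$. Since the top kernel of $Q_\nu(y)$ has norm one,
$$\|Q_\nu(y)\xi\|\ge\frac{t}{2n}.$$
Hence $\mu(E\cap J)\le2n\Lambda|J|$ for every bounded interval $J$, and $\mu|_E$ is absolutely continuous. ∎

## 6. Proof of Theorem C

Let $\kappa_m$ be the free cumulants of $F=I_q(f)$. The product formula gives the sum-of-squares identity (see [KNPS] and [NP13, Lemma 5.1])
$$\kappa_4=\sum_{r=1}^{q-1}\|f\frown_rf\|^2. \tag{9}$$
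Also $\kappa_3=\tau(F^3)$ equals $\langle f\frown_{q/2}f,f\rangle$ for even $q$ and vanishes for odd $q$. Thus $|\kappa_3|\le\kappa_4^{1/2}$.

### 6.1 Bounds for all cumulants

**Lemma 4.** *If $\kappa_4\le1$ and $m\ge4$, then*
$$|\kappa_m|\le(q+1)^m\,\kappa_4^{\max\{1,\ m/(8q)\}}.$$

*Proof.* Place $m$ consecutive blocks of $q$ points on a circle. Iterating (2) gives
$$\tau(F^m)=\sum_\pi\int_\pi f^{\otimes m}.$$
The sum is over noncrossing pairings with no pair inside a block, and the integral identifies paired variables [KNPS]. These pairings correspond to the iterated contractions of [NP13], indexed by sequences in $\{0,\dots,q\}^{m-1}$. So there are at most $(q+1)^m$ of them.

Call the set of pairs joining two given blocks a *link*, if it is nonempty. The links form a noncrossing graph on the blocks. Its components form a noncrossing partition, and the integral is multiplicative over them. Conversely, connected pairings on the classes of a noncrossing partition assemble into an admissible $\pi$. By the moment–cumulant formula [NS], $\kappa_m$ is the sum over those $\pi$ whose graph is connected.

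Fix a connected $\pi$. Every link has fewer than $q$ pairs, so every block has between $2$ and $q$ links. Since $\pi$ is noncrossing and has no pair inside a block, a link occupies an interval in each of its two blocks. For the same reason, a link between cyclically consecutive blocks is a contraction $f\frown_rf$ with $1\le r<q$.

The generalized Cauchy–Schwarz inequality [KNPS] bounds a pairing integral, with no pair inside one kernel, by the product of the $L^2$ norms of the kernels. Given vertex-disjoint links, we may first integrate along them. Since $\|f\|=1$, the product of the norms of the merged kernels then bounds $|\int_\pi f^{\otimes m}|$. We make two choices of links.

*First choice.* We claim that there are two vertex-disjoint links, each joining consecutive blocks. If all links join consecutive blocks, the graph is the $m$-cycle and the claim is clear.

Otherwise, call a link between non-consecutive blocks a *chord*, and fix one. On each side of it, choose a chord (possibly the same one) that cuts off a minimal arc on that side. A block strictly inside this arc lies on no chord, by minimality and noncrossing. It is therefore linked to both of its neighbours. We obtain two such blocks $v,v'$, which are distinct and not consecutive. The links $\{v,v+1\}$ and $\{v',v'+1\}$ prove the claim.

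By (9), this choice gives $|\int_\pi f^{\otimes m}|\le\kappa_4$.

*Second choice.* We use a matching, as Schulte and Thäle [ST] do on Wiener chaos. Call a link *initial* if it contains the first point of one of its blocks. It then occupies the first $r$ variables of that block, for some $1\le r<q$. Let $A_r$ be the integral operator whose kernel is $f$, split after the $r$-th variable. The merged kernel has norm at most $\|A_r\|\,\|f\|$. By mirror symmetry of $f$ and (9),
$$\|A_r\|^2\le\|A_rA_r^*\|_{HS}=\|f\frown_{q-r}f\|\le\kappa_4^{1/2}.$$

Take a maximal family of vertex-disjoint initial links, of size $\nu$. Every block has an initial link. So every block is either an endpoint of the family or linked to one. Hence $m\le2\nu+2\nu(q-1)=2q\nu$, and
$$\Big|\int_\pi f^{\otimes m}\Big|\le\kappa_4^{\nu/4}\le\kappa_4^{m/(8q)}.$$
Summing the better of the two bounds over $\pi$ proves the lemma. ∎

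### 6.2 From cumulants to the density

This step follows the approach of Bercovici and Voiculescu [BV]. Assume that $M$ is small enough in terms of $q$. By Lemma 4,
$$h(w)=\sum_{m\ge3}\kappa_mw^{m-1}$$
converges on $|w|\le4$ and satisfies $|h|\le\varepsilon:=C_qM$ there. Indeed, the terms with $m\ge8q$ are dominated by a geometric series of sum $O_q(\kappa_4)$, and each earlier term is $O_q(M)$.

Put $K(w)=w^{-1}+w+h(w)$. Since $h$ is real on the real axis, Cauchy's estimate gives, for $0<|w|\le2$,
$$\operatorname{Im}K(w)=(1-|w|^{-2}+\vartheta)\operatorname{Im}w\quad\text{for some }\vartheta\in[-\varepsilon,\varepsilon]. \tag{10}$$

The Cauchy transform $G(z)=\tau((z-F)^{-1})$ satisfies $K(G(z))=z$ for large $z$ [NS]. This identity extends to the unbounded component of $\{z\in\mathbb C^+:|G(z)|<2\}$. At a boundary point $z\in\mathbb C^+$ of that component we would have $|G(z)|=2$ and $\operatorname{Im}G(z)<0$. Then (10) would give $\operatorname{Im}z<0$, a contradiction. So the component is all of $\mathbb C^+$.

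In particular $G$ is bounded, and $\mu_F$ has density $-\pi^{-1}\operatorname{Im}G(x+i0)$. For almost every real $x$, the limit $w=G(x+i0)$ satisfies $|w|\le2$ and solves
$$w^2-zw+1+wh(w)=0 \tag{11}$$
with $z=x$. If $w$ is not real, (10) gives $|w|=1+O(\varepsilon)$, and hence $|x|\le2+O(\varepsilon)<5/2$.

For complex $|z|\le5/2$ and $|w|=3$ we have $|w^2|-|zw-1|\ge1/2$. By Rouché's theorem, (11) has exactly two roots $w_1,w_2$ in $|w|<3$. Their power sums are contour integrals over $|w|=3$. It follows that $\Delta(z)=(w_1-w_2)^2$ is holomorphic near the disc $|z|\le5/2$, is real for real $z$, and satisfies
$$\Delta(z)=z^2-4+O(\varepsilon). \tag{12}$$
For real $z$, the two roots are either both real or complex conjugates. Therefore
$$p_F(x)=\frac1{2\pi}\sqrt{(-\Delta(x))_+}\ 1_{\{|x|<5/2\}}. \tag{13}$$

By (12) and Rouché's theorem, $\Delta$ has exactly two zeros in the disc, $a=-2+O(\varepsilon)$ and $b=2+O(\varepsilon)$. They are real by symmetry. The function $\Delta(z)/((z-a)(z-b))$ equals $1+O(\varepsilon)$ on $|z|=5/2$, and hence inside. Taking $\psi$ to be its square root gives the formula in part 2.

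### 6.3 The distances

For real $u$ and $v\neq0$,
$$|\sqrt{u_+}-\sqrt{v_+}|\le\min\big\{|u-v|^{1/2},\ |u-v|\,|v|^{-1/2}\big\}.$$
With (12) and (13), this gives
$$|p_F(x)-p_\sigma(x)|\le C\min\big\{\varepsilon^{1/2},\ \varepsilon|4-x^2|^{-1/2}\big\}\,1_{\{|x|<5/2\}}.$$
The first bound completes part 2. The second is integrable, so $d_{\rm Kol}\le d_{\rm TV}\le C\varepsilon$.

For $W_\infty$, first map $[a,b]$ onto $[-2,2]$ by an increasing affine map. This moves points by $O(\varepsilon)$, and the image measure has density $(1+O(\varepsilon))p_\sigma$. Let $\Psi_1$ be its distribution function, and let $\Psi$ be that of $\sigma$. On $(-2,2)$,
$$\log\frac{\Psi_1}{1-\Psi_1}=\log\frac{\Psi}{1-\Psi}+O(\varepsilon).$$
The derivative of $\log(\Psi/(1-\Psi))$ is $p_\sigma/(\Psi(1-\Psi))$, which is bounded below by a positive constant. So the monotone transport map $\Psi^{-1}\circ\Psi_1$ also moves points by $O(\varepsilon)$. Hence $W_r\le W_\infty\le C\varepsilon$.

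This proves the upper bounds in part 1 for $M\le\varepsilon_q$. For $M>\varepsilon_q$ they hold after enlarging $C_q$, because by (2) both measures are supported in $[-q-1,q+1]$.

For the lower bounds, note that $x^3$ and $x^4$ are Lipschitz on this interval, so $M\le C_qW_1(\mu_F,\sigma)$. Finally, $W_1\le W_r$ and $W_1\le2(q+1)d_{\rm Kol}\le2(q+1)d_{\rm TV}$. ∎
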